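\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bproof}{\noindent{\bf Proof: }}
\newcommand{\eproof}{\hfill $\Box$\\}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cR}{{\cal R}}
\newcommand{\e}{\varepsilon}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Stability, corona factorization and $C^*$-algebras of separated graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is shown that the corona factorization property does not imply that
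stability is characterized by the absence of unital quotients and bounded
traces, and that it does not imply $\omega$-comparison. The counterexample is
simple, separable and unital, has real rank zero and stable rank one, and has a
unique tracial state. The proof rests on a $C^*$-analogue of Bergman's theorem
on universally adjoined isomorphisms. As a second consequence, the monoid of
projections of the $C^*$-algebra of a finitely separated graph is the graph
monoid, as conjectured by Ara and Goodearl. In particular, every conical
abelian monoid is the Murray--von Neumann monoid of a $C^*$-algebra.
\end{abstract}

\section{Introduction}

Following M.\ R{\o}rdam \cite{Ror:survey}, we call a separable $C^*$-algebra
$A$ {\em regular} if a full hereditary subalgebra of $A\otimes\cK$ is stable as
soon as it has neither a non-zero unital quotient nor a non-zero bounded trace.
B.\ Blackadar \cite{Bla} found that bounded traces are the only obstruction to
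stability of an AF-algebra. J.\ Hjelmborg \cite[Theorem 2.14]{Hje} proved that
the two obstructions are the only ones for $C^*$-algebras of locally finite
graphs without sinks. He asked for which $C^*$-algebras stability is
characterized in this way, and he observed that an extension of stable algebras
in this class is stable (see \cite[section 2.2.5]{Hje}). Our goal is to decide
whether the corona factorization property, which has since become the standard
hypothesis for the extension problem, also describes this class.

By definition, $A$ has the {\em corona factorization property} if every full
projection in the multiplier algebra of $A\otimes\cK$ is properly infinite.
D.\ Kucerovsky and P.\ W.\ Ng \cite{KN} showed that for separable $A$ this is
equivalent to
\begin{equation}
\label{cfp}
M_m(D)\ \mbox{stable}\ \Longrightarrow\ D\ \mbox{stable},
\end{equation}
for all $m\in\bN$ and all full hereditary subalgebras $D$ of $A\otimes\cK$. They
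also showed that it forces every extension of a separable stable algebra by
$A\otimes\cK$ to be stable. Regular algebras clearly satisfy (\ref{cfp}), while
R{\o}rdam's algebra in \cite{Ror:sns} does not. E.\ Ortega, F.\ Perera and
M.\ R{\o}rdam \cite{OPR2} expressed both properties through the Cuntz semigroup.
Their condition of {\em $\omega$-comparison} implies the stability criterion
above, with $2$-quasitraces in place of traces, and it implies the corona
factorization property. Whether the converse implications hold has been an open
problem. J.\ Bosa and H.\ Petzka \cite{BP} separated the two properties for
abstract ordered semigroups, but to our knowledge no $C^*$-algebra was known to
do so.

The answer is negative, even for simple unital algebras of real rank zero and
stable rank one with a unique tracial state (Theorem \ref{main}). A variant of
the construction gives an algebra of the same kind without the corona
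factorization property (Theorem \ref{no_cfp}). So Blackadar's criterion does
not extend from simple AF-algebras to simple algebras of real rank zero and
stable rank one, and it is not restored by assuming corona factorization.

In section \ref{free} we determine how the comparison of projections in a
$C^*$-algebra changes when an equivalence between two projections, or a
projection cutting the spectrum of a self-adjoint element, is freely adjoined.
Theorem \ref{comparison} says that only the obvious relations appear. For rings
and universally adjoined isomorphisms this is a theorem of G.\ Bergman
\cite{Ber}. Our proof is analytic, and it borrows two known devices. One is
linearization (cf.\ \cite{Pis,HT}). The other is to combine a separation
argument with the reconstruction of a unitary from Gram matrices, as in
\cite{HM} and in the S-procedure of control theory \cite{MT}. The additional
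step is to complete a square in the separating form, which removes one
occurrence of the new operator at a time.

In section \ref{graphs} the result is applied to the separated graphs of P.\ Ara
and K.\ R.\ Goodearl. They computed the monoid of projective modules of the
Leavitt path algebra of such a graph \cite{AG1}, and conjectured that the
$C^*$-algebra has the same monoid \cite[section 7]{AG2}. For ordinary row-finite
graphs this is known from \cite{AMP}. The conjecture is proved in Theorem
\ref{ag}. It is also shown that every separable unital $C^*$-algebra embeds in
one of real rank zero without any change in the comparison of its projections
(Theorem \ref{rr0}). The counterexamples are constructed in section
\ref{stability}, which does not depend on section \ref{graphs}.

\section{Comparison of projections in free extensions.}
\label{free}

\subsection{Preliminaries}

A projection {\em over} a $C^*$-algebra $A$ is a projection in some $M_n(A)$.
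The monoid of Murray--von Neumann classes of such projections is denoted by
$V(A)$, and it carries the algebraic preorder. Its image in $K_0(A)$ is
$K_0(A)^+$, and $h\ge0$ means $h\in K_0(A)^+$. We write
$\bZ_+=\{0,1,2,\dots\}$. Inner products are linear in the first variable.

Let $P\in M_n(A)$ and $Q\in M_m(A)$ be projections. A {\em map
$x\colon P\to Q$ over $A$} is an element of $QM_{m,n}(A)P$. It is {\em bounded
below} if $x^*x\ge\e P$ for some $\e>0$, and then
\[
\coker x=Q-x(x^*x)^{-1}x^*
\]
is a projection with $P\oplus\coker x\sim Q$. The maps which are bounded below
form an open set, on which the class of $\coker x$ is locally constant. This
class is also unchanged if $x$ is followed by an invertible map $Q\to Q'$. When
$A$ is represented on $H$, the range of $P$ in $H^n$ is denoted by $H_P$.

\subsection{Two extensions}
\label{two}

Let $A$ be a separable unital $C^*$-algebra. Let $\cR$ be a family of unital
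representations of $A$ on separable Hilbert spaces which separates the points
of $A$ and is closed under finite direct sums, up to unitary equivalence. One of
the following two kinds of data is fixed.
\begin{itemize}
\item[(I)] Projections $p,q$ over $A$ such that $\dim H_p=\dim H_q$ for every
member of $\cR$. A {\em solution} is a unitary $u\colon H_p\to H_q$, regarded as
a matrix of operators on $H$.
\item[(II)] A self-adjoint element $a\in A$ and a number $\delta>0$. In a given
representation let $F_+,F_0,F_-$ be the spectral projections of $a$ for
$(\delta,\infty)$, $[-\delta,\delta]$ and $(-\infty,-\delta)$. A {\em solution}
is a projection $e$ on $H$ with $F_+\le e\le 1-F_-$.
\end{itemize}
Every member of $\cR$ has a solution. Form the direct sum over all pairs
consisting of a member of $\cR$ and a solution in it. Let $B$ be the
$C^*$-algebra generated there by $A$ and the entries of $u$, respectively by $A$
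and $e$. Then $B$ is separable and contains $A$ as a unital subalgebra. If the
members of $\cR$ are finite dimensional, then $B$ is residually finite
dimensional.

In case (I) we have $p\sim q$ over $B$. In case (II) the self-adjoint element
\begin{equation}
\label{gap}
\big((a-\delta)_++\delta e\big)-\big((-a-\delta)_++\delta(1-e)\big)
\end{equation}
is invertible in $B$, and its distance to $a$ is at most $2\delta$.

In case (I) let $\equiv$ be the smallest congruence on $V(A)$ with
$[p]\equiv[q]$. In case (II) let $\equiv$ be equality. The {\em new maps} are
$u\colon p\to q$ and $u^*\colon q\to p$ in case (I), and $e\colon1\to1$ in
case (II).

\begin{definition}
Let $P,Q$ be projections over $A$. A map $x\colon P\to Q$ over $B$ has length at
most $N$ if it can be written as
\begin{equation}
\label{length}
x=b_0+\sum_{j=1}^Nb_jy_j,\qquad y_i=g_iz_i,\qquad
z_i=c_{i0}+\sum_{1\le j<i}c_{ij}y_j,
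\end{equation}
where $g_1,\dots,g_N$ are new maps and all $b_j$ and $c_{ij}$ are maps over $A$.
\end{definition}

Sums and products of maps of finite length have finite length, as one sees by
concatenating the lists of $y_i$'s. Hence the maps of finite length are dense
among all maps $P\to Q$ over $B$.

\subsection{Separation}

In this section $x$ is bounded below and is given by (\ref{length}) with
$N\ge1$. We replace the outputs of the new maps by independent variables. A {\em
trial} consists of a member of $\cR$, a vector $\xi\in H_P$, and for each $i$ a
vector $\omega_i$ in the target space of $g_i$ (that is, in $H_q$, $H_p$ or
$H$). No solution is involved. Put
\[
\zeta_i=c_{i0}\xi+\sum_{j<i}c_{ij}\omega_j,\qquad
\sigma=b_0\xi+\sum_{j=1}^Nb_j\omega_j .
\]
In case (I) put $(\alpha_i,\beta_i)=(\zeta_i,\omega_i)$ if $g_i=u$, and
$(\alpha_i,\beta_i)=(\omega_i,\zeta_i)$ if $g_i=u^*$. Thus $\alpha_i\in H_p$ and
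$\beta_i\in H_q$. Set
\[
\Gamma_{ij}=\la\beta_i,\beta_j\ra-\la\alpha_i,\alpha_j\ra .
\]
In case (II) put $(\alpha_i,\beta_i)=(\omega_i,\zeta_i-\omega_i)$ and set
$\Gamma_{ij}=\la\alpha_i,\beta_j\ra$. In this case a trial is also required to
satisfy
\begin{equation}
\label{admissible}
F_-\alpha_i=0,\qquad F_+\beta_i=0,\qquad i=1,\dots,N.
\end{equation}

\begin{lemma}
\label{separation}
There are $\e>0$ and a matrix $\Lambda\in M_N(\bC)$ with $\Lambda_{NN}\ne0$,
Hermitian in case (I), such that for every trial
\begin{equation}
\label{certificate}
\|\sigma\|^2\ge\e\|\xi\|^2+\re\sum_{i,j}\Lambda_{ij}\Gamma_{ij}.
\end{equation}
\end{lemma}

\bproof
Call a trial normalized if $\|\xi\|^2+\sum_i\|\omega_i\|^2=1$, and let $\Omega$
be the set of pairs $(\|\sigma\|^2,\Gamma)\in\bR\times M_N(\bC)$ coming from
normalized trials. The set $\Omega$ is bounded. It is convex, because two trials
can be multiplied by $t^{1/2}$ and $(1-t)^{1/2}$ and placed in the direct sum of
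their representations.

We show that $(0,0)$ is not in the closure of $\Omega$. Suppose to the contrary
that there is a sequence of normalized trials with $\|\sigma\|\to0$ and
$\Gamma\to0$. We first find solutions such that
\begin{equation}
\label{almost}
\|g_i\zeta_i-\omega_i\|\to0,\qquad i=1,\dots,N.
\end{equation}

In case (I) let $\alpha\colon\bC^N\to H_p$ and $\beta\colon\bC^N\to H_q$ be the
operators with columns $\alpha_i$ and $\beta_i$. If $H_p=0$ there is nothing to
do. Otherwise we may pass to a multiple of the representation and assume that
$\dim H_p=\dim H_q\ge N$. Write $\alpha=v|\alpha|$ and $\beta=v'|\beta|$ with
isometries $v$ and $v'$, and choose a unitary $u\colon H_p\to H_q$ with $uv=v'$.
Then
\[
\|u\alpha-\beta\|=\big\||\alpha|-|\beta|\big\|
\le\|\alpha^*\alpha-\beta^*\beta\|^{1/2}\to0,
\]
which gives (\ref{almost}).

In case (II) let $\alpha,\beta\colon\bC^N\to F_0H$ have columns $F_0\alpha_i$
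and $F_0\beta_i$. By (\ref{admissible}) we have
$\Gamma_{ij}=\la F_0\alpha_i,F_0\beta_j\ra$, so $\|\alpha^*\beta\|\to0$. Choose
positive numbers $\eta\to0$ with $\eta\ge\|\alpha^*\beta\|$, and let $e_0$ be
the spectral projection of $\alpha\alpha^*$ for $(\eta,\infty)$. Then
\[
\|(F_0-e_0)\alpha\|^2\le\eta,\qquad
\|e_0\beta\|^2\le\eta^{-1}\|\alpha^*\beta\|^2\le\eta .
\]
The projection $e=F_++e_0$ is a solution, and
$e\zeta_i-\omega_i=e_0\beta_i-(F_0-e_0)\alpha_i$. This gives (\ref{almost}).

From (\ref{almost}) and induction on $i$ we get $\|y_i\xi-\omega_i\|\to0$. Hence
$\|x\xi-\sigma\|\to0$, and so $\|x\xi\|\to0$. As $x$ is bounded below,
$\|\xi\|\to0$. But then $\|\omega_i\|\to0$ for all $i$, which contradicts the
normalization.

The separation theorem now gives $\kappa\in\bR$, $\Lambda\in M_N(\bC)$ and
$\e>0$ such that $\kappa s-\re\sum\Lambda_{ij}\Gamma_{ij}\ge2\e$ for all
$(s,\Gamma)\in\Omega$. Since $s\ge0$ we may increase $\kappa$, and after scaling
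we may assume that $\kappa=1$. In case (I) the matrices $\Gamma$ are Hermitian,
so $\Lambda$ can be replaced by its Hermitian part. Since $\Omega$ is bounded, a
small real change of $\Lambda_{NN}$ makes it non-zero and preserves the
inequality with $\e$ in place of $2\e$. Now (\ref{certificate}) follows by
homogeneity.
\eproof

\begin{lemma}
\label{last}
One can write $x=x_0+bgc$, where $g$ is a new map, $b$ is a map over $A$, and
the column $\binom{x_0}{c}$ has length at most $N-1$, so that the following
holds for some $\e>0$ and some non-zero scalar $\lambda$. For every member of
$\cR$, every solution in it, and every $\xi\in H_P$:
\begin{itemize}
\item[(I)] $\lambda$ is real, and for all $\omega$ in the target space of $g$,
\begin{equation}
\label{ineqI}
\|x_0\xi+b\omega\|^2\ge\e\|\xi\|^2+\lambda\big(\|\omega\|^2-\|c\xi\|^2\big).
\end{equation}
\item[(II)] For all $\omega\in H$ with $F_-\omega=0$ and $F_+(c\xi-\omega)=0$,
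\begin{equation}
\label{ineqII}
\|x_0\xi+b\omega\|^2\ge\e\|\xi\|^2+\re\big(\lambda\la\omega,c\xi-\omega\ra\big).
\end{equation}
\end{itemize}
\end{lemma}

\bproof
Take $\e$ and $\Lambda$ from Lemma \ref{separation}. Put $\lambda=\Lambda_{NN}$,
$g=g_N$ and $b=b_N$. For $j<N$ put $\mu_j=\Lambda_{jN}/\lambda$ and
$\nu_j=\overline{\Lambda_{Nj}/\lambda}$. There is a scalar matrix $\Lambda'$
such that for all vectors $v_i,v_j'$,
\begin{equation}
\label{square}
\sum_{i,j\le N}\Lambda_{ij}\la v_i,v_j'\ra
=\lambda\Big\la v_N+\sum_{j<N}\mu_jv_j,\ v_N'+\sum_{j<N}\nu_jv_j'\Big\ra
+\sum_{i,j<N}\Lambda'_{ij}\la v_i,v_j'\ra .
\end{equation}
Fix a solution. We use only trials in which $\omega_j=y_j\xi$ for $j<N$, while
$\omega_N$ is free. For these, $\zeta_j=z_j\xi$ for all $j\le N$, and
$\Gamma_{ij}=0$ for $i,j<N$. So the terms involving $\Lambda'$ do not contribute
to (\ref{certificate}).

{\bf Case (I):} Here $\nu_j=\mu_j$. Interchanging $p$ and $q$ if necessary, we
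may assume that $g=u$. For $j<N$ let $a_j=z_j$ if $g_j=u$, and let $a_j=y_j$ if
$g_j=u^*$. Then $ua_j$ is the other one of $y_j$ and $z_j$, and
$\alpha_j=a_j\xi$, $\beta_j=ua_j\xi$. Set
\[
c=z_N+\sum_{j<N}\mu_ja_j,\qquad
x_0=b_0+\sum_{j<N}b_jy_j-b\sum_{j<N}\mu_jua_j .
\]
Then $x=x_0+buc$. Given $\omega\in H_q$, choose $\omega_N$ so that
$\omega=\omega_N+\sum_{j<N}\mu_j\beta_j$. Then $\sigma=x_0\xi+b\omega$, and
(\ref{square}) turns (\ref{certificate}) into (\ref{ineqI}).

{\bf Case (II):} For $j<N$ we have $\alpha_j=ez_j\xi$ and
$\beta_j=(1-e)z_j\xi$, so (\ref{admissible}) holds for these indices. Set
\[
c=z_N+\sum_{j<N}\mu_jy_j+\sum_{j<N}\nu_j(z_j-y_j),\qquad
x_0=b_0+\sum_{j<N}b_jy_j-b\sum_{j<N}\mu_jy_j .
\]
Then $x=x_0+bec$. Given $\omega$ as in the statement, choose $\omega_N$ so that
$\omega=\alpha_N+\sum_{j<N}\mu_j\alpha_j$. Then
$c\xi-\omega=\beta_N+\sum_{j<N}\nu_j\beta_j$, so (\ref{admissible}) holds for
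$i=N$ as well. Again $\sigma=x_0\xi+b\omega$, and (\ref{square}) turns
(\ref{certificate}) into (\ref{ineqII}).

In both cases $x_0$ and $c$ are formed from $y_1,\dots,y_{N-1}$ and maps over
$A$ in the manner of (\ref{length}). Hence $\binom{x_0}{c}$ has length at most
$N-1$.
\eproof

\subsection{Comparison}

\begin{theorem}
\label{comparison}
Let $A\subseteq B$ be one of the extensions of section \ref{two}. Let $P,Q$ be
projections over $A$, and let $x\colon P\to Q$ be a map over $B$ which is bounded
below. Then there is a projection $R$ over $A$ such that
\[
R\sim\coker x\ \mbox{over $B$},\qquad [P]+[R]\equiv[Q]\ \mbox{in $V(A)$}.
\]
\end{theorem}

\bproof
After a small perturbation $x$ has length at most $N$ for some $N$, and we use
induction on $N$. If $N=0$, then $x$ is a map over $A$ and we take $R=\coker x$.
Otherwise write $x=x_0+bgc$ as in Lemma \ref{last}.

{\bf Case (I), $\lambda<0$:} For $t\in[0,1]$ put $\omega=tgc\xi$ in
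(\ref{ineqI}). Then $\|\omega\|\le\|c\xi\|$, so $x_0+tbgc$ is bounded below.
Hence $\coker x\sim\coker x_0$, and the induction hypothesis applies to $x_0$.

{\bf Case (I), $\lambda>0$:} Write $g\colon r\to r'$, where $\{r,r'\}=\{p,q\}$.
Taking $\xi=0$ in (\ref{ineqI}) shows that $b\colon r'\to Q$ is bounded below.
Put $Q_0=\coker b$ and $b^+=(b^*b)^{-1}b^*$. Both are over $A$, and
\begin{equation}
\label{exchange}
[Q]=[Q_0]+[r']\equiv[Q_0]+[r].
\end{equation}
For $s\in[0,1]$ consider
\[
x'_s=\begin{pmatrix}Q_0x_0\\ c+s\,g^*b^+x_0\end{pmatrix}\colon P\to Q_0\oplus r .
\]
If $s>0$, then $x'_s$ is the composition of $x_0+s^{-1}bgc$ with the invertible
map $\binom{Q_0}{s\,g^*b^+}\colon Q\to Q_0\oplus r$. The map $x_0+s^{-1}bgc$ is
bounded below by (\ref{ineqI}) with $\omega=s^{-1}gc\xi$. If $s=0$, put
$\omega=-b^+x_0\xi$ in (\ref{ineqI}) to get
\[
\|Q_0x_0\xi\|^2+\lambda\|c\xi\|^2\ge\e\|\xi\|^2 .
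\]
Thus every $x'_s$ is bounded below, and $\coker x\sim\coker x'_1\sim\coker x'_0$.
The map $x'_0$ has length at most $N-1$. The induction hypothesis and
(\ref{exchange}) finish this case.

{\bf Case (II):} The set of $z\in\bC$ with $\re(\lambda z(1-\bar z))=0$ is a
circle or a line through $0$ and $1$. Let $\gamma\colon[0,1]\to\bC$ be a path in
this set from $0$ to $1$. Choose a continuous function $f\colon\bR\to[0,1]$ which
is $0$ on $(-\infty,-\delta]$ and $1$ on $[\delta,\infty)$, and put
\[
T_s=\gamma\big((1-s)e+sf(a)\big),\qquad s\in[0,1].
\]
Then $T_0=e$ and $T_1\in A$. Moreover $F_-T_s=0$ and $F_+(1-T_s)=0$, and the
operator $\lambda(1-T_s)^*T_s$ has real part zero. Putting $\omega=T_sc\xi$ in
(\ref{ineqII}) we see that $x_0+bT_sc$ is bounded below for all $s$. Hence
$\coker x\sim\coker(x_0+bT_1c)$, and $x_0+bT_1c$ has length at most $N-1$. This
completes the induction.
\eproof

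\begin{corollary}
\label{order}
Let $P,Q$ be projections over $A$, and let $h\in K_0(A)$.
\begin{itemize}
\item[(i)] $P\sim Q$ over $B$ if and only if $[P]\equiv[Q]$.
\item[(ii)] In case (II), $P\lesssim Q$ over $B$ if and only if $P\lesssim Q$
over $A$.
\item[(iii)] Suppose that the image of $h$ in $K_0(B)$ is positive. Then
$h\in K_0(A)^++\bZ([q]-[p])$ in case (I), and $h\in K_0(A)^+$ in case (II).
\end{itemize}
\end{corollary}

\bproof
The ``if'' parts are clear. For the converse in (i), apply the theorem to a
partial isometry implementing $P\sim Q$. Its cokernel is zero, so $R=0$.
Statement (ii) is immediate from the theorem. In (iii) write $h=[Q]-[P]$. Then
$P\oplus1_n\lesssim Q\oplus1_n$ over $B$ for some $n$, and the theorem applies.
\eproof

\section{$C^*$-algebras of separated graphs and real rank zero.}
\label{graphs}

\subsection{Separated graphs}

A {\em finitely separated graph} $(E,C)$ is a directed graph $E=(E^0,E^1,r,s)$
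together with a partition $C$ of $E^1$ into non-empty finite sets $X$, such that
the edges in each $X$ have a common source $s(X)$. The algebra $C^*(E,C)$ of
\cite{AG2} is the universal $C^*$-algebra generated by mutually orthogonal
projections $\{P_v\colon v\in E^0\}$ and partial isometries
$\{S_f\colon f\in E^1\}$ such that for every $X\in C$,
\begin{equation}
\label{ck}
S_f^*S_{f'}=\delta_{f,f'}P_{r(f)}\quad(f,f'\in X),\qquad
P_{s(X)}=\sum_{f\in X}S_fS_f^* .
\end{equation}
The algebra of a row-finite graph is obtained by taking $C$ to consist of the
non-empty sets $s^{-1}(v)$. The {\em graph monoid} $M(E,C)$ is the abelian monoid
with generators $a_v$, $v\in E^0$, and relations
$a_{s(X)}=\sum_{f\in X}a_{r(f)}$ for $X\in C$. We shall use that
$K_0(C^*(E,C))$ is generated by the classes $[P_v]$, which is part of
\cite[Theorem 5.2]{AG2}.

\begin{theorem}
\label{ag}
For every finitely separated graph $(E,C)$, the map $a_v\mapsto[P_v]$ is an
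isomorphism of $M(E,C)$ onto $V(C^*(E,C))$.
\end{theorem}

\bproof
By the universal properties and continuity of $V$, both monoids are direct
limits over the finite subgraphs whose edge sets are unions of members of $C$.
So we may assume that $E$ is finite. We show by induction on the number of
members of $C$ that the theorem holds and that all $P_v$ are non-zero. If $C$ is
empty, the algebra is $\bC^{E^0}$ and this is clear.

Let $X\in C$, and let $A$ be the algebra of the separated graph obtained by
deleting the edges in $X$. Put $p=\bigoplus_{f\in X}P_{r(f)}$ and $q=P_{s(X)}$.
The relations (\ref{ck}) for $X$ say that the row $u=(S_f)_{f\in X}$ satisfies
$u^*u=p$ and $uu^*=q$. Let $\cR$ consist of the unital representations of $A$ on
separable Hilbert spaces in which $H_p$ and $H_q$ are infinite dimensional, and
form the extension $B$ of case (I). Any unital representation of $C^*(E,C)$ on a
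separable space is a direct summand of one given by a member of $\cR$ and a
solution: add a faithful representation of $A$ of infinite multiplicity, with
any solution. Hence $B=C^*(E,C)$. In particular the $P_v$ remain non-zero.

By the induction hypothesis, $M(E,C)$ is the quotient of $V(A)$ by $\equiv$. So
the map in the theorem is injective by Corollary \ref{order}(i). Let $R'$ be a
projection over $B$. Since $K_0(B)$ is generated by the $[P_v]$, there are
projections $P,Q$ over $A$ with $P\oplus R'\sim Q$ over $B$. Thus $R'$ is
equivalent to the cokernel of a map $P\to Q$ which is bounded below. By Theorem
\ref{comparison}, $R'$ is equivalent to a projection over $A$. This proves
surjectivity.
\eproof

An abelian monoid is {\em conical} if a sum of non-zero elements is never zero.
This holds for $V(A)$, and it is the only restriction.

\begin{corollary}
\label{realization}
Every conical abelian monoid $M$ is isomorphic to $V(A)$ for some $C^*$-algebra
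$A$. If $M$ is countable, then $A$ can be chosen separable.
\end{corollary}

\bproof
We argue as in \cite{AG1}. Let $E^0=M\setminus\{0\}$. For each pair $(x,y)$ of
vertices let $C$ contain a set of two edges with source $x+y$ and with ranges $x$
and $y$. Then $M(E,C)\cong M$.
\eproof

\subsection{Real rank zero}

Recall from \cite{BrP} that a unital $C^*$-algebra has real rank zero if its
invertible self-adjoint elements are dense among all its self-adjoint elements.

\begin{theorem}
\label{rr0}
Every separable unital $C^*$-algebra $A$ is a unital subalgebra of a separable
$C^*$-algebra $B$ of real rank zero such that $V(A)\to V(B)$ is injective and is
an embedding of preordered sets.
\end{theorem}

\bproof
Construct $A=A_0\subseteq A_1\subseteq\cdots$ by extensions of type (II), each
time taking for $\cR$ all unital representations on separable spaces. Arrange
that every pair $(a,\delta)$ is used at some step, where $a$ runs through a
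countable dense subset of the self-adjoint part of each $A_i$ and $\delta$ runs
through the positive rationals. The inductive limit $B$ has real rank zero by
(\ref{gap}). The remaining statements follow from Corollary \ref{order} and
continuity of $V$.
\eproof

\subsection{Examples}

\begin{description}
\item[Example (i):] Let $E$ have two vertices $v$ and $w$, and let $C$ consist of
a set of $m$ edges and a set of $n$ edges from $v$ to $w$, where $2\le m<n$. Then
$V(C^*(E,C))=\la a\mid ma=na\ra$ with $a=[P_w]$. So $P_w\otimes1_j$ is finite for
$j<m$ and properly infinite for $j\ge m$.

\item[Example (ii):] Apply Corollary \ref{realization} to
$\la a,b\mid 2a=a+b=2b\ra$, pass to a full unital corner, and apply Theorem
\ref{rr0}. The result is a $C^*$-algebra of real rank zero with projections
$p,q$ over it such that $p\oplus p\sim p\oplus q\sim q\oplus q$ but
$p\not\sim q$. This algebra is not separative in the sense of \cite{AGOP}.
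\end{description}

\section{Stability and the corona factorization property.}
\label{stability}

\subsection{Stability and projections}

Let $D$ be a $C^*$-algebra with an increasing approximate unit
$(p_n)_{n=1}^\infty$ of projections. By \cite[Theorem 3.3]{HR} and
\cite[Lemma 2.1]{Hje}, $D$ is stable if and only if
\begin{equation}
\label{criterion}
\mbox{for each $n$ there is $n'>n$ with $p_n\lesssim p_{n'}-p_n$.}
\end{equation}
If $A$ is separable of real rank zero, then every hereditary subalgebra of
$A\otimes\cK$ has such an approximate unit \cite{BrP}. The next lemma is a
special case of the main result of \cite{OPR1}.

\begin{lemma}
\label{monoid_cfp}
Let $A$ be separable and of real rank zero. Suppose that whenever
$x,z_1,z_2,\ldots\in V(A)$ and $m\in\bN$ satisfy $x\le mz_j$ for all $j$, there
is $k$ with $x\le z_1+\cdots+z_k$. Then $A$ has the corona factorization
property.
\end{lemma}

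\bproof
We verify (\ref{cfp}). Let $(p_n)$ be an increasing approximate unit of
projections for $D$, and fix $n$. If $M_m(D)$ is stable, then (\ref{criterion})
gives $n=n_0<n_1<\cdots$ such that $z_j=[p_{n_j}-p_{n_{j-1}}]$ satisfies
$[p_n]\le m[p_{n_{j-1}}]\le mz_j$. Hence $p_n\lesssim p_{n_k}-p_n$ for some $k$,
and $D$ is stable.
\eproof

For a class $w\in V(A)$, the property of $\omega$-comparison \cite{OPR2} requires
that $w\le y_1+\cdots+y_n$ for some $n$ whenever $(k_j+1)w\le k_jy_j$ for all
$j$, with $k_j\in\bN$. This is the only instance of it that we need.

\begin{lemma}
\label{nonstable}
Let $A$ be simple, separable and unital, and put $w=[1]$. Suppose that
$y_n\in V(A)$ and $k_n\in\bN$ satisfy
\begin{equation}
\label{sequence}
2k_nw\le k_ny_n,\qquad w\not\le y_1+\cdots+y_n,\qquad n\in\bN .
\end{equation}
Then $A$ does not have $\omega$-comparison, and $A\otimes\cK$ has a full
hereditary subalgebra $D$ which is not stable, has no non-zero unital quotient,
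and has no non-zero bounded trace or $2$-quasitrace. If $k_n=2$ for all $n$, then
$M_2(D)$ is stable.
\end{lemma}

\bproof
The first statement is clear. Choose mutually orthogonal projections
$q_n\in A\otimes\cK$ with $[q_n]=y_n$. Let $D$ be the hereditary subalgebra with
approximate unit $p_n=q_1+\cdots+q_n$. It is simple and non-unital. A non-zero
bounded trace or $2$-quasitrace on $D$ induces a non-zero additive map
$\tau\colon V(D)=V(A)\to[0,\infty)$ which is bounded on the classes $[p_n]$. But
$\tau(w)>0$ because $w$ is an order unit, and $\tau([p_n])\ge2n\tau(w)$. So there
is none.

If $D$ were stable, repeated use of (\ref{criterion}) would give
$w\le k_1y_1\le[p_n]$ for some $n$, contrary to (\ref{sequence}). If $k_n=2$ for
all $n$, then for each $n$ there is $j$ with $2[p_n]\le jw\le2[p_{n+j}-p_n]$, so
$M_2(D)$ satisfies (\ref{criterion}).
\eproof

\subsection{Adding inequalities}

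From now on an {\em RFD algebra} means a separable, unital, residually finite
dimensional $C^*$-algebra. Inclusions of RFD algebras need not preserve units. A
finite dimensional representation $\pi$ of $A$, possibly degenerate, gives a rank
homomorphism $d_\pi\colon K_0(A)\to\bZ$ which is non-negative on $K_0(A)^+$. The
letter $\pi$ will always denote such a representation.

\begin{lemma}
\label{inequality}
Let $A$ be an RFD algebra, and let $\rho\in K_0(A)$ satisfy $d_\pi(\rho)>0$ for
some $\pi$. Then there is an RFD algebra $B\supseteq A$ such that $\rho\ge0$ in
$K_0(B)$, and such that every $h\in K_0(A)$ which is positive in $K_0(B)$ belongs
to $K_0(A)^++\bZ_+\rho$.
\end{lemma}

\bproof
Write $\rho=[q]-[p]$, and let $f$ be the unit of the second summand of
$A\oplus\bC$. Let $\cR$ consist of the finite dimensional unital representations
of $A\oplus\bC$ in which $p\oplus f$ and $q$ have the same rank. Any finite
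dimensional representation of $A$ gives $\rho$ positive rank after a large
multiple of $\pi$ has been added to it. It can then be completed to a member of
$\cR$ in which $f$ is non-zero. So $\cR$ separates points. Let $B$ be the
extension of type (I) of $A\oplus\bC$ for the pair $p\oplus f$ and $q$. Then
$\rho=[f]\ge0$ in $K_0(B)$. If $h$ is positive in $K_0(B)$, then Corollary
\ref{order} gives
\[
(h,0)=(h',j)+t(\rho,-1)\quad\mbox{in}\quad K_0(A)\oplus\bZ,
\]
with $h'\ge0$, $j\in\bZ_+$ and $t\in\bZ$. Hence $t=j\ge0$.
\eproof

We shall add inequalities which force the hypothesis of Lemma \ref{monoid_cfp},
while keeping $w\not\le y_1+\cdots+y_n$. The inequalities are grouped in rules.
The $l$-th rule demands that $r_l+Z\ge0$ for a fixed class $r_l$ and every
sufficiently large positive class $Z$. Each rule is applied infinitely often. To
keep the effects from accumulating, we also control the larger cone in which
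$r_l$ itself is declared positive, since the rule does not change that cone.

\begin{definition}
A stage consists of an RFD algebra $A$, the class $w\in K_0(A)$ of a non-zero
projection, a class $Y\in K_0(A)^+$, and a finite list of rules
$(r_l,m_l,c_l)$, $1\le l\le L$, where $r_l\in K_0(A)$, $m_l,c_l\in\bN$ and
$m_lr_l\ge w$. With $c_0=n_0=1$, $n_l=m_1\cdots m_l$ and
\[
G_l(A)=K_0(A)^++\bZ_+r_1+\cdots+\bZ_+r_l,
\]
it is required that
\begin{equation}
\label{invariant}
n_lY-c_lw\notin G_l(A),\qquad l=0,1,\dots,L.
\end{equation}
\end{definition}

Every $d_\pi$ is non-negative on $G_l(A)$, because $m_jr_j\ge w\ge0$ for all $j$.
Also, $d_\pi(w)>0$ for some $\pi$.

\begin{lemma}
\label{moves}
Each of the following can be achieved by passing from a given stage to a stage
with an algebra $B\supseteq A$. The data of the new stage are the images of the
old data, except as indicated in (iv) and (v).
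\begin{itemize}
\item[(i)] Given $a=a^*\in A$ and $\delta>0$: the algebra $B$ has the same unit
as $A$, and contains an invertible self-adjoint element within $2\delta$ of $a$.
\item[(ii)] Given projections $p,q$ over $A$ with the same class in $K_0(A)$:
$p\sim q$ over $B$.
\item[(iii)] Given $h\in K_0(A)$ with $d_\pi(h)>0$ for some $\pi$: $mh\ge0$ in
$K_0(B)$ for some $m\in\bN$.
\item[(iv)] Given an integer $k>n_L$: there is $y\in K_0(B)^+$ with
$2kw\le ky$, and $Y$ is replaced by $Y+y$.
\item[(v)] Given $r\in K_0(A)$ and $m\in\bN$ with $mr\ge w$: a rule $(r,m,c)$ is
appended to the list.
\item[(vi)] Given $1\le j\le L$ and $Z\in K_0(A)^+$ with $m_jZ\ge c_jw$:
$r_j+Z\ge0$ in $K_0(B)$.
\end{itemize}
\end{lemma}

\bproof
In each case we must verify (\ref{invariant}). Put $h_l=n_lY-c_lw$. Note that if
$B$ comes from Lemma \ref{inequality}, then
\begin{equation}
\label{descent}
h\in K_0(A),\quad h\in G_l(B)\quad\Longrightarrow\quad h\in G_l(A)+\bZ_+\rho .
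\end{equation}
This is seen by applying that lemma to $h-\sum_{i\le l}t_ir_i$ for suitable
$t_i\in\bZ_+$.

{\bf (i) and (ii):} Use the extension of type (II), respectively (I), with $\cR$
the family of all finite dimensional unital representations. In (ii), $p$ and $q$
have equal rank in all of these. By Corollary \ref{order}(iii), no element of
$K_0(A)\setminus K_0(A)^+$ becomes positive in $K_0(B)$. So (\ref{invariant})
persists.

{\bf (iii):} Choose $m\in\bN$ larger than $d_\pi(h_l)$ for all $l\le L$, and apply
Lemma \ref{inequality} with $\rho=mh$. Suppose that $h_l\in G_l(B)$. By
(\ref{descent}), $h_l\in G_l(A)+tmh$ for some $t\in\bZ_+$, and $t\ge1$ by
(\ref{invariant}). Then $d_\pi(h_l)\ge m$, a contradiction.

{\bf (iv):} Let $y$ be the class of the unit of the second summand of
$A\oplus\bC$. Apply Lemma \ref{inequality} to $A\oplus\bC$ and $\rho=k(y-2w)$,
which has positive rank in the representation on the second summand. Suppose that
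$h_l+n_ly\in G_l(B)$. By (\ref{descent}),
\[
h_l+n_ly=h'+iy+tk(y-2w)\quad\mbox{in}\quad K_0(A)\oplus\bZ y,
\]
with $h'\in G_l(A)$ and $i,t\in\bZ_+$. The coefficients of $y$ give $n_l=i+tk$.
Since $k>n_l$ we have $t=0$. Thus $h_l\in G_l(A)$, a contradiction.

{\bf (v):} Take $B=A$. Choose $\pi$ with $d_\pi(w)>0$, and then $c\in\bN$ with
$d_\pi(mn_LY-cw)<0$. Since $d_\pi\ge0$ on $G_{L+1}(A)$, condition
(\ref{invariant}) holds for $l=L+1$.

{\bf (vi):} Put $\rho=r_j+Z$. If $d_\pi(w)>0$ then $d_\pi(\rho)>0$, so Lemma
\ref{inequality} applies. Suppose that $h_l\in G_l(B)$. By (\ref{descent}) and
(\ref{invariant}),
\[
n_lY-c_lw=h'+t(r_j+Z),\qquad h'\in G_l(A),\quad t\ge1 .
\]
If $l\ge j$, the right hand side lies in $G_l(A)$, which is impossible. If $l<j$,
then
\[
n_lY-Z=c_lw+h'+tr_j+(t-1)Z\in G_j(A).
\]
As $n_j\ge m_jn_l$, it follows that
\[
h_j=m_j(n_lY-Z)+(m_jZ-c_jw)+(n_j-m_jn_l)Y\in G_j(A).
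\]
This contradicts (\ref{invariant}) for the index $j$.
\eproof

\subsection{Stability}

\begin{theorem}
\label{main}
There is a simple, separable, unital $C^*$-algebra $A$ of real rank zero and
stable rank one, with a unique tracial state, such that the following three
statements hold.
\begin{itemize}
\item[(a)] $A$ has the corona factorization property.
\item[(b)] $A\otimes\cK$ has a full hereditary subalgebra which is not stable,
although it has no non-zero unital quotient and no non-zero bounded trace or
$2$-quasitrace. In particular, $A$ is not regular.
\item[(c)] $A$ does not have $\omega$-comparison.
\end{itemize}
\end{theorem}

\bproof
Start from the stage with $A_0=\bC$, $w=[1_{A_0}]$, $Y=0$ and $L=0$. We construct
stages with algebras $A_0\subseteq A_1\subseteq\cdots$, identifying classes with
their images in later algebras. Each $A_i$ gives rise to the following countably
many requests. They refer to the parts of Lemma \ref{moves}, applied to the stage
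which is current when the request is considered.
\begin{itemize}
\item[(1)] For $a$ in a fixed countable dense subset of the self-adjoint part of
$A_i$, and for rational $t\ne0$ and $\delta>0$: apply (i) to $a-t1$, where $1$ is
the unit of the current algebra.
\item[(2)] For each pair of classes in $V(A_i)$: apply (ii).
\item[(3)] For $x,x'\in V(A_i)$ with $x\ne0$: choose $\pi$ with $d_\pi(x)>0$ and
$n\in\bN$ with $d_\pi(nx-x')>0$, and apply (iii) to $nx-x'$.
\item[(4)] For $h\in K_0(A_i)$: apply (iii).
\item[(5)] Apply (iv) with $k=n_L+1$.
\item[(6)] For $r\in K_0(A_i)$ and $m\in\bN$: apply (v).
\item[(7)] For $j\in\bN$ and $Z\in K_0(A_i)$: apply (vi).
\end{itemize}
One request is considered at each step, and nothing is done if the hypothesis of
the relevant part of the lemma fails. By a diagonal enumeration we arrange that
every request is considered at infinitely many steps. Let $A_\infty$ be the
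inductive limit. Recall that an equality or inequality in $K_0(A_\infty)$ holds
in $K_0(A_i)$ for all large $i$.

{\bf Real rank, stable rank and simplicity.} Let $a,t,\delta$ be as in (1), and
let $1_n$ be the unit of the algebra to which the request is applied. We obtain
an invertible self-adjoint $a'\in A_{n+1}$ within $2\delta$ of $a-t1_n$. Then
$a'-t(1-1_n)$ is invertible in the unitization of $A_\infty$, and it lies within
$2\delta$ of $a-t1$. So $A_\infty$ has real rank zero. By (2), the map
$V(A_\infty)\to K_0(A_\infty)$ is injective, and we identify $V(A_\infty)$ with
$K_0(A_\infty)^+$. By (3), every non-zero element of $V(A_\infty)$ is an order
unit. Since each ideal is generated by its projections, $A_\infty$ is simple.

Put $A=1_{A_0}A_\infty1_{A_0}$. This is a simple, separable, unital algebra of
real rank zero with $V(A)=V(A_\infty)$ and $[1_A]=w$. It has cancellation of
projections. A unital algebra of real rank zero with cancellation has stable rank
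one (see \cite{BH}).

{\bf The trace.} The algebra $A$ is the closure of an increasing union of unital
RFD subalgebras $1_{A_0}A_i1_{A_0}$. A weak$^*$ limit point of tracial states on
these gives a tracial state on $A$. Suppose that there are two different ones. By
real rank zero they induce different states $s_1,s_2$ on $K_0(A)$. Hence there is
$h\in K_0(A)$ with $s_1(h)>0>s_2(h)$. Choose $n\in\bN$ with $s_2(nh+w)<0$. None of
$h$, $-h$ and $nh+w$ has a positive multiple in $K_0(A)^+$. So the hypothesis of
(iii) failed when request (4) was considered for each of them. Since
representations restrict to subalgebras, there is then an $i$ such that
\[
d_\pi(h)\le0,\qquad d_\pi(-h)\le0,\qquad d_\pi(nh+w)\le0
\]
for every finite dimensional representation $\pi$ of $A_i$. Thus $d_\pi(w)\le0$
for all such $\pi$, which is impossible because $A_i$ is RFD.

{\bf (a):} We verify the hypothesis of Lemma \ref{monoid_cfp}. Suppose that
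$x\le mz_i$ for all $i$. We may assume that $x\ne0$. Then $x$ is an order unit,
so after increasing $m$ we also have $w\le mz_i$ for all $i$. Put
\[
r=z_1+\cdots+z_{m+1}-x .
\]
Since $m(z_1+\cdots+z_m)\ge mx$ and $mz_{m+1}\ge w$, we have $mr\ge w$. By (6), a
rule $(r,m,c)$ was appended at some step. The class $Z=z_{m+2}+\cdots+z_{m+1+c}$
is positive and satisfies $mZ\ge cw$. By (7), $r+Z\ge0$. This says that
$x\le z_1+\cdots+z_{m+1+c}$.

{\bf (b) and (c):} Let $y_1,y_2,\ldots$ be the classes produced by (5), and let
$k_1,k_2,\ldots$ be the integers used. Then $2k_nw\le k_ny_n$, and at each stage
$Y$ is the sum of the $y_n$ produced so far. If $w\le y_1+\cdots+y_n$ held in
$V(A)$, then $Y-w$ would be positive at all sufficiently late stages. This
contradicts (\ref{invariant}) with $l=0$. So (\ref{sequence}) holds, and Lemma
\ref{nonstable} completes the proof.
\eproof

\begin{theorem}
\label{no_cfp}
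There is a simple, separable, unital $C^*$-algebra $A$ of real rank zero and
stable rank one, with a unique tracial state, such that $A\otimes\cK$ has a
hereditary subalgebra $D$ for which $M_2(D)$ is stable and $D$ is not. In
particular, $A$ does not have the corona factorization property.
\end{theorem}

\bproof
Repeat the construction without the requests (6) and (7). These were used only in
the proof of (a). Now $L=0$ at every stage, so (5) is always applied with $k=2$.
The conclusion follows from Lemma \ref{nonstable}.
\eproof

\subsection{Remarks}

Among simple unital algebras of real rank zero and stable rank one with a unique
trace, both inclusions in
\[
\{\mbox{regular}\}\subseteq\{\mbox{corona factorization property}\}
\subseteq\{\mbox{all}\}
\]
are therefore strict. For the algebra $A$ of Theorem \ref{main}, every extension
of a separable stable algebra by $A\otimes\cK$ is stable, by \cite{KN}. So a
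positive solution of the extension problem for $A\otimes\cK$ does not give the
stability criterion of \cite{Hje} for its hereditary subalgebras. The subalgebra
$D$ in Theorem \ref{main}(b) is simple and has no bounded trace, yet by
(\ref{cfp}) no matrix algebra over it is stable.

The algebras above are built from free constructions, and we do not claim that
they are nuclear or exact. It is not decided here whether the corona
factorization property implies regularity for nuclear algebras. Nor is it decided
whether a simple algebra with the corona factorization property must be stably
finite or purely infinite. The latter is true in real rank zero (cf.\
\cite{OPR1}).

\end{document}
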